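\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\begin{document}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\C{{\mathbb C}}
\def\MM{{\mathcal M}} \def\BB{{\mathcal B}}
\def\Ker{{\rm Ker}\,} \def\Id{{\rm Id}} \def\Sym{{\rm Sym}}
\newcommand{\para}{\par\bigskip\noindent}

\title{\bf Left-orderings of the Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
This paper deals with the orderability of the Artin groups. Let $A$ be an Artin group, let $W$ be its Coxeter group, and let $P$ be the pure Artin group. We prove that the epimorphism $A \to W$ always factors through a left-orderable group. Hence $A$ is left-orderable if and only if $P$ is. We deduce that every Artin group of spherical type is left-orderable, which settles the remaining types $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$. We then prove that an Artin group is left-orderable as soon as its free of infinity standard parabolic subgroups are, and that all the Artin groups of FC type or of extra-large type are left-orderable. In each case the ordering can be chosen to well-order the positive monoid. Finally, we show that the Artin group of type $F_4$ is locally indicable, so that an Artin group of spherical type is locally indicable exactly when its Coxeter group is solvable.
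\end{abstract}

\noindent
{\bf AMS Subject Classification:} Primary 20F36. Secondary 20F60, 57K20.

\section{Introduction}

In all that follows $S$ is a finite set and $(m_{s,t})_{s,t \in S}$ is a {\it Coxeter matrix}: $m_{s,s}=1$, and $m_{s,t}=m_{t,s} \in \{2,3,\dots,\infty\}$ for $s \neq t$. We write $\Pi(x,y:m)$ for the alternating word $xyx\cdots$ of length $m$. The associated {\it Artin group} is
\[
A= \langle \sigma_s,\ s \in S \ |\ \Pi(\sigma_s,\sigma_t:m_{s,t}) = \Pi(\sigma_t,\sigma_s:m_{s,t}) \text{ for } s \neq t,\ m_{s,t} \neq \infty \rangle\,.
\]
The {\it Coxeter group} $W$ is the quotient of $A$ by the relations $\sigma_s^2=1$. We denote by $\theta: A \to W$ the quotient map, and we identify $\theta(\sigma_s)$ with $s$. The kernel $P$ of $\theta$ is the {\it pure Artin group}. The submonoid of $A$ generated by the $\sigma_s$'s is denoted by $A^+$. For $X \subset S$, the groups defined by the restriction of the matrix to $X$ are denoted by $A_X$, $W_X$ and $P_X$.

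\para
We say that $A$ is of {\it spherical type} if $W$ is finite. A subset $X \subset S$ is {\it free of infinity} if $m_{s,t} \neq \infty$ for all $s,t \in X$. We say that $A$ is of {\it FC type} if $W_X$ is finite for every such $X$, and of {\it extra-large type} if $m_{s,t} \ge 4$ for all $s \neq t$.

\para
A group is {\it left-orderable} if it carries a {\it left-ordering}, that is, a total order such that $f<g$ implies $hf<hg$. The algebra of such a group over any field has no zero divisors and only trivial units. A group is {\it locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. This property is stronger than left-orderability.

\para
Dehornoy \cite{Dehor} discovered that the braid group $\BB_n$ is left-orderable, and Laver \cite{Laver} showed that his ordering well-orders the positive braids. It has since been asked which Artin groups are left-orderable and, first of all, whether those of spherical type are (see \cite{DDRW}, \cite{MulRol}). The groups of types $B_n$ and $I_2(m)$ embed in braid groups, and the group of type $H_3$ embeds in that of type $D_6$ \cite{Crisp}. The group of type $D_n$ embeds in the mapping class group of a surface with boundary \cite{PerVan}, which is left-orderable \cite{RouWie}. This method stops there, because Wajnryb \cite{Wajnr} proved that the groups of types $E_6$, $E_7$ and $E_8$ have no embedding in a mapping class group which sends the generators to Dehn twists. To our knowledge, the question has remained open for these three types and for $F_4$ and $H_4$, although Marin \cite{Marin} proved that the corresponding pure groups are residually torsion-free nilpotent. Outside the spherical type, the known cases include the right-angled Artin groups \cite{DucThi}, and the Artin groups with even labels which are of FC type \cite{BlMaPa} or of large type \cite{Blasc}.

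\para
Our approach has a parallel in the study of the roots in the mapping class groups by Bonatti and Paris \cite{BonPar}. They show that two $m$-th roots of a pseudo-Anosov element differ by a symmetry of finite order, and they give two ways of getting rid of such symmetries. The first is to require the surface to have a boundary (\cite{BonPar}, Theorem 4.5). The second is to work in a pure subgroup, for instance by imposing a congruence condition on the action on homology (\cite{BonPar}, Theorem 6.1).

\para
In an Artin group the symmetries to be removed are the elements of $W$, and we use a boundary and a congruence condition one after the other. We let $A$ act on a surface with boundary, without asking the action to be faithful. An element which acts non-trivially receives its sign from the boundary. An element which acts trivially also acts trivially on homology, and this means that its Burau matrix is congruent to the identity modulo $q+1$. Such matrices form a left-orderable group. An element which still has no sign has a trivial Burau matrix, and setting $q=1$ shows that it is pure. This leads to the following.

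\para
{\bf Theorem 3.4.} {\it Let $A$ be any Artin group. Then there exist a left-ordered group $\bar A$ and an epimorphism $\rho: A \to \bar A$ such that $\Ker \rho \subset P$, and $\rho(a \sigma_s a^{-1})>1$ for all $a \in A$ and all $s \in S$.}

\para
A left-ordering of $A$ has the {\it subword property} if $ab<a\sigma_s b$ for all $a,b \in A$ and all $s \in S$.

\para
{\bf Corollary 3.5.} {\it An Artin group $A$ is left-orderable if and only if $P$ is left-orderable. In that case $A$ has a left-ordering with the subword property, and this ordering well-orders $A^+$.}

\para
Note that left-orderability does not pass in general from a finite index subgroup to a torsion-free group which contains it, as the Hantzsche--Wendt group shows. Together with Marin's theorem, Corollary 3.5 answers the above question in the spherical case.

\para
{\bf Theorem 4.1.} {\it Every Artin group of spherical type is left-orderable.}

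\para
Mulholland and Rolfsen \cite{MulRol} determined which irreducible Artin groups of spherical type are locally indicable, with the single exception of the type $F_4$. The same strategy, applied to another quotient, shows that this last group is locally indicable. The classification then takes a simple form.

\para
{\bf Theorem 4.4.} {\it An Artin group of spherical type is locally indicable if and only if its Coxeter group is solvable.}

\para
Corollary 3.5 is also useful when $W$ is infinite, because the pure groups admit retractions that the Artin groups do not have. Section 5 contains the following three results.

\para
{\bf Theorem 5.1.} {\it An Artin group $A$ is left-orderable if and only if $A_X$ is left-orderable for every free of infinity subset $X \subset S$.}

\para
{\bf Corollary 5.2.} {\it Every Artin group of FC type is left-orderable.}

\para
{\bf Theorem 5.3.} {\it Every Artin group of extra-large type is left-orderable.}

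\para
We do not prove that all the Artin groups are left-orderable, and our orderings are less explicit than Dehornoy's. The following questions remain.

\para
{\bf Question 1.} Is every pure Artin group left-orderable? By Corollary 3.5 and Theorem 5.1, this is equivalent to the left-orderability of all the Artin groups, and one may assume that $S$ is free of infinity. We do not know the answer for the affine type $\tilde E_8$.

\para
{\bf Question 2.} Let $A$ be of type $E_8$ and let $X \subset S$. Is $A_X$ convex for some left-ordering of $A$?

\section{Preliminaries}

\subsection{Left-orderable groups}

A left-ordering of a group $G$ is determined by its {\it positive cone} $\{g \in G;\ g>1\}$. This can be any subsemigroup which does not contain $1$ and which contains exactly one of $g$, $g^{-1}$ for each $g \neq 1$. The next lemma gathers standard facts (see \cite{ClaRol}).

\para
{\bf Lemma 2.1.} {\it
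\begin{enumerate}
\item
The class of left-orderable groups contains the free groups. It is closed under taking subgroups, arbitrary direct products, free products, and increasing unions.
\item
Let $\varphi: G \to H$ be a homomorphism, where $H$ and $\Ker \varphi$ are left-ordered. Then $G$ has a left-ordering in which $g>1$ if and only if either $\varphi(g)>1$, or $g$ is a positive element of $\Ker \varphi$.
\item
The class of locally indicable groups is closed under taking subgroups and extensions. A residually torsion-free nilpotent group is locally indicable and left-orderable.
\end{enumerate}}
\qed

\para
We will also use the following consequence of Bass--Serre theory \cite{Serre}. If a subgroup $N$ of $G_1 \ast_{G_0} G_2$ meets every conjugate of $G_0$ trivially, then $N$ is the free product of a free group and of groups of the form $N \cap gG_ig^{-1}$.

\para
{\bf A congruence subgroup.} Let $\Lambda=\Z[q,q^{-1}]$. We denote by $U_n$ the kernel of the homomorphism $GL_n(\Lambda) \to GL_n(\Z)$ obtained by setting $q=-1$. The following is proved in the same way as Magnus ordered the free groups.

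\para
{\bf Lemma 2.2.} {\it The group $U_n$ is left-orderable.}

\para
{\bf Proof.} Order lexicographically the additive group of $n \times n$ integer matrices. Each $X \in U_n \setminus \{\Id\}$ can be uniquely written $X=\Id+(q+1)^kY$, where $k \ge 1$ and $Y$ is a matrix over $\Lambda$ with $Y(-1) \neq 0$. Call $k$ the depth of $X$ and $Y(-1)$ its leading term, and declare $X$ positive if its leading term is positive. The leading term of $X^{-1}$ is $-Y(-1)$. Suppose that $X$ and $X'$ are positive. If their depths are different, then $XX'$ has the same leading term as the factor of smaller depth. Otherwise, the leading term of $XX'$ is the sum of the two leading terms. In both cases $XX'$ is positive.
\qed

\subsection{Surfaces with non-empty boundary}

Let $\Sigma$ be a compact connected oriented surface with $\partial\Sigma \neq \emptyset$ and $\chi(\Sigma)<0$. Its mapping class group $\MM(\Sigma)$ is taken relative to the boundary. We denote by $\tau_c$ the right-handed Dehn twist along a simple closed curve $c$. Two twists $\tau_c$ and $\tau_d$ commute if $c$ and $d$ are disjoint, and $\tau_c\tau_d\tau_c=\tau_d\tau_c\tau_d$ if $c$ and $d$ cross exactly once. We fix the sign of the intersection form on $H_1(\Sigma,\Z)$ so that $\tau_c$ acts by
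\begin{equation}\label{twist}
x \mapsto x+ \langle [c],x \rangle\, [c]\,.
\end{equation}

\para
{\bf Theorem 2.3 (Rourke, Wiest \cite{RouWie}; see also \cite{ShoWie}).} {\it The group $\MM(\Sigma)$ has a left-ordering in which $\tau_c>1$ for every non-contractible simple closed curve $c$.}
\qed

\para
Let us recall the ordering. Choose a sequence of disjoint oriented proper arcs which cut $\Sigma$ into a disk. A mapping class is positive if the first of these arcs that it does not fix, up to isotopy relative to the endpoints, is sent to its right. A right-handed twist never sends an arc to its left (see also \cite{HoKaMa}), and this gives the inequality $\tau_c>1$.

\subsection{Coxeter groups and pure Artin groups}

{\bf Theorem 2.4 (Tits, see \cite{Bourb}).} {\it Let $V$ be a real vector space with basis $\{v_s;\ s \in S\}$. Then the formulas $s(v_s)=-v_s$ and $s(v_t)=v_t+2\cos(\pi/m_{s,t})\,v_s$ for $t \neq s$ define a faithful representation of $W$ on $V$. Here $\cos(\pi/\infty)=1$.}
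\qed

\para
{\bf Theorem 2.5.} {\it Let $X \subset S$.
\begin{enumerate}
\item
{\rm (See \cite{Bourb}, \cite{Lek})} The natural homomorphisms $W_X \to W$ and $A_X \to A$ are injective. In particular, $P \cap A_X=P_X$.
\item
{\rm (Godelle, Paris \cite{GodPar}; see also \cite{BluPar})} There exists a homomorphism $\pi_X: P \to P_X$ which is the identity on $P_X$.
\end{enumerate}}
\qed

\para
{\bf Theorem 2.6 (Marin \cite{Marin}).} {\it If $A$ is of spherical type, then $P$ is residually torsion-free nilpotent.}
\qed

\para
Theorem 2.6 rests on the faithfulness of the Krammer representations of types $A$, $D$, $E$, proved by Cohen and Wales \cite{CohWal} and by Digne \cite{Digne}.

\para
{\bf The Garside element.} Assume $A$ to be of spherical type. We will need the following facts from \cite{BriSai} and \cite{Delig}. All the reduced expressions of the longest element $w_0$ of $W$ lift to the same element $\Delta \in A^+$. Its square is central, and, for each $a \in A$, we have $a\Delta^{2k} \in A^+$ for $k$ large enough. If $W$ is irreducible, then the center $Z(A)$ is generated by $\Delta$ when $w_0$ is central in $W$, and by $\Delta^2$ otherwise. The group $P$ is the fundamental group of the complement of the complexified reflecting hyperplanes, and $\Delta^2$ is the class of the loop $t \mapsto e^{2i\pi t}x_0$, where $x_0$ is the base point. So, the winding number around one hyperplane is a homomorphism $\nu: P \to \Z$ such that $\nu(\Delta^2)=1$.

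\section{From Artin groups to pure Artin groups}

\subsection{Bipartite graphs}

In this subsection $\Gamma$ is a finite simplicial graph with vertex set $I$, and $n=|I|$. We assume $\Gamma$ to be bipartite, and we fix signs $\varepsilon_i \in \{\pm 1\}$, $i \in I$, so that adjacent vertices have opposite signs. We denote by $A(\Gamma)$ the Artin group with $m_{i,j}=3$ if $i$ and $j$ are adjacent, and $m_{i,j}=2$ for the other pairs $i \neq j$. We recall two classical representations of $A(\Gamma)$ (see \cite{Squie} for the first and \cite{PerVan} for the second).

\para
{\bf The Burau representation.} Let $\{e_i;\ i \in I\}$ be the standard basis of $\Lambda^n$. Define endomorphisms $E_i$ by
\[
E_i(e_j)= \left\{ \begin{array}{ll}
-(1+q)\,e_i & \text{if } j=i\,,\\
e_i & \text{if } j \text{ is adjacent to } i \text{ and } \varepsilon_i=1\,,\\
q\,e_i & \text{if } j \text{ is adjacent to } i \text{ and } \varepsilon_i=-1\,,\\
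0 & \text{otherwise}\,.
\end{array} \right.
\]

\para
{\bf Lemma 3.1.} {\it The mapping $\sigma_i \mapsto \Id+E_i$ defines a homomorphism $\beta: A(\Gamma) \to GL_n(\Lambda)$.}

\para
{\bf Proof.} We have $E_i^2=-(1+q)E_i$, thus $\Id+E_i$ is invertible, with inverse $\Id+q^{-1}E_i$. If $i \neq j$ are not adjacent, then $E_iE_j=E_jE_i=0$. If they are adjacent, then $E_iE_jE_i=qE_i$, thus
\[
(\Id+E_i)(\Id+E_j)(\Id+E_i)= \Id+E_i+E_j+E_iE_j+E_jE_i\,,
\]
and the right hand side is symmetric in $i$ and $j$.
\qed

\para
{\bf The geometric representation.} For each $i \in I$ take an oriented annulus with oriented core $c_i$. For each edge $\{i,j\}$ of $\Gamma$, plumb the two corresponding annuli along a square so that $c_i$ and $c_j$ cross once, with $\langle [c_i],[c_j] \rangle=\varepsilon_i$. This condition is consistent because $\varepsilon_j=-\varepsilon_i$. We use disjoint squares for distinct edges. Then attach bands along the boundary, if necessary, to obtain a connected oriented surface $\Sigma$ with $\chi(\Sigma)<0$. The mapping $\sigma_i \mapsto \tau_{c_i}$ defines a homomorphism $\mu: A(\Gamma) \to \MM(\Sigma)$.

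\para
{\bf Lemma 3.2.} {\it Let $a \in A(\Gamma)$. If $\mu(a)=1$, then $\beta(a) \in U_n$.}

\para
{\bf Proof.} The $i$-th annulus contains a proper arc of $\Sigma$ which crosses $c_i$ once and misses the other cores. So, the classes $[c_i]$ are linearly independent, and $e_i \mapsto [c_i]$ embeds $\Z^n$ in $H_1(\Sigma,\Z)$. At $q=-1$ the definition of $E_i$ reads $E_i(e_j)=\langle [c_i],[c_j] \rangle\, e_i$ for all $j \in I$. By (\ref{twist}), it follows that the specialization of $\beta(a)$ at $q=-1$ is the restriction to $\Z^n$ of the action of $\mu(a)$ on $H_1(\Sigma,\Z)$.
\qed

\subsection{Arbitrary Coxeter matrices}

Now $A$ is any Artin group. We map it to the Artin group of a bipartite graph by unfolding, a technique due in this setting to Crisp \cite{Crisp} and Paris \cite{Paris}. The product form used below is close to the unfoldings defined by means of fusion rings (see \cite{HenLic}). We will not need the map to be injective.

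\para
{\bf Lemma 3.3.} {\it There exist a finite bipartite graph $\Gamma$ and a homomorphism $\varphi: A \to A(\Gamma)$ such that each $\varphi(\sigma_s)$ is a non-empty product of standard generators, and $\Ker(\beta \circ \varphi) \subset P$.}

\para
{\bf Proof.} Let $\mathcal E$ be the set of pairs $e=\{s,t\}$ such that $m_e=m_{s,t} \ge 3$. For each $e \in \mathcal E$ we define a connected bipartite graph $G_e$ and a positive function $p_e$ on its vertices. If $m_e \neq \infty$, then $G_e$ is the path with vertices $1, \dots, m_e-1$, and $p_e(k)=\sin(k\pi/m_e)$. If $m_e=\infty$, then $G_e$ is a cycle of length $4$, and $p_e=1$. In both cases, for each vertex $x$ of $G_e$,
\begin{equation}\label{eigen}
\sum_{y \text{ adjacent to } x} p_e(y)= 2\cos(\pi/m_e)\,p_e(x)\,.
\end{equation}
Let $\Omega$ be the product of the vertex sets of the $G_e$'s (a single point if $\mathcal E=\emptyset$). The vertex set of $\Gamma$ is $I=S \times \Omega$. We join $(s,\omega)$ to $(t,\omega')$ if $e=\{s,t\}$ belongs to $\mathcal E$, the coordinates $\omega_e$ and $\omega'_e$ are adjacent in $G_e$, and all the other coordinates of $\omega$ and $\omega'$ agree. Choose alternating signs on the vertices of each $G_e$, and give $(s,\omega)$ the product of the signs of the coordinates of $\omega$. This shows that $\Gamma$ is bipartite.

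\para
Set $I_s=\{s\} \times \Omega$. No two vertices of $I_s$ are adjacent, so we can define $\varphi(\sigma_s)=\prod_{i \in I_s} \sigma_i$. If $m_{s,t}=2$, then there is no edge between $I_s$ and $I_t$, thus $\varphi(\sigma_s)$ and $\varphi(\sigma_t)$ commute. Suppose that $3 \le m=m_{s,t}<\infty$. Then the full subgraph spanned by $I_s \cup I_t$ is a disjoint union of paths with $m-1$ vertices, and along each path the vertices belong alternately to $I_s$ and $I_t$. In the braid group $\BB_m$, the product $x$ of the generators of odd index and the product $y$ of the generators of even index satisfy $\Pi(x,y:m)=\Delta=\Pi(y,x:m)$ (see \cite{BriSai}). Generators lying in distinct paths commute, thus $\varphi(\sigma_s)$ and $\varphi(\sigma_t)$ satisfy the required relation. So, $\varphi$ is a homomorphism.

\para
Set $q=1$ and let $A$ act on $\R^I$ through $\beta \circ \varphi$. Then $\sigma_s$ acts as $\Id+\sum_{i \in I_s}E_i$. Consider the linearly independent vectors
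\[
v_s= \sum_{\omega \in \Omega} \Big( \prod_{e \in \mathcal E} p_e(\omega_e) \Big)\, e_{(s,\omega)}\,, \quad s \in S\,.
\]
We have $\sigma_s(v_s)=-v_s$. For $t \neq s$ we have $\sigma_s(v_t)=v_t+2\cos(\pi/m_{s,t})\,v_s$. This is clear if $m_{s,t}=2$, and follows from (\ref{eigen}) otherwise. Hence $A$ acts on the span of the $v_s$'s through $\theta$ and the faithful representation of Theorem 2.4. We conclude that $\beta(\varphi(a))=\Id$ implies $\theta(a)=1$.
\qed

\para
{\bf Theorem 3.4.} {\it Let $A$ be any Artin group. Then there exist a left-ordered group $\bar A$ and an epimorphism $\rho: A \to \bar A$ such that $\Ker \rho \subset P$, and $\rho(a \sigma_s a^{-1})>1$ for all $a \in A$ and all $s \in S$.}

\para
{\bf Proof.} Take $\Gamma$ and $\varphi$ as in Lemma 3.3, and let $\bar A$ be the image of
\[
\rho=(\mu \circ \varphi,\ \beta \circ \varphi): A \to \MM(\Sigma) \times GL_n(\Lambda)\,.
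\]
We have $\Ker \rho \subset P$ by Lemma 3.3. By Lemma 3.2, the kernel of the projection $\bar A \to \MM(\Sigma)$ is contained in $\{1\} \times U_n$, thus it is left-orderable by Lemma 2.2. We order $\MM(\Sigma)$ as in Theorem 2.3, and then $\bar A$ as in Lemma 2.1.2. The image of $a\sigma_sa^{-1}$ in $\MM(\Sigma)$ is a non-empty product of right-handed Dehn twists along non-contractible curves, therefore $\rho(a\sigma_sa^{-1})>1$.
\qed

\para
{\bf Corollary 3.5.} {\it An Artin group $A$ is left-orderable if and only if $P$ is left-orderable. In that case $A$ has a left-ordering with the subword property, and this ordering well-orders $A^+$.}

\para
{\bf Proof.} If $A$ is left-orderable, then so is its subgroup $P$. Suppose that $P$ is left-orderable. Then so is $\Ker \rho$, and Lemma 2.1.2 provides a left-ordering of $A$ in which $1<b^{-1}\sigma_sb$ for all $b \in A$ and all $s \in S$. Multiplying on the left by $ab$, we get $ab<a\sigma_sb$.

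\para
The last assertion follows from Laver's argument \cite{Laver}. Let $a_1,a_2,\dots$ be a sequence in $A^+$, and write each $a_k$ as a positive word. By Higman's lemma \cite{Higma}, there exist $k<l$ such that the $l$-th word is obtained from the $k$-th one by inserting letters (possibly none). Then $a_k \le a_l$, so the sequence is not strictly decreasing.
\qed

\section{Artin groups of spherical type}

\subsection{Left-orderability}

{\bf Theorem 4.1.} {\it Every Artin group of spherical type is left-orderable.}

\para
{\bf Proof.} The group $P$ is left-orderable by Theorem 2.6 and Lemma 2.1.3, thus $A$ is left-orderable by Corollary 3.5.
\qed

\para
{\bf Corollary 4.2.} {\it Let $A$ be an irreducible Artin group of spherical type. Then $A/Z(A)$ acts faithfully on the circle by orientation preserving homeomorphisms.}

\para
{\bf Proof.} Take a left-ordering with the subword property, and let $\delta \in \{\Delta,\Delta^2\}$ be the generator of $Z(A)$. For each $a \in A$ there exists $k \ge 1$ such that $\delta^ka$ and $a^{-1}\delta^k$ belong to $A^+$, hence $\delta^{-k} \le a \le \delta^k$. So, $\delta$ is central and cofinal. The quotient of a left-ordered group by the subgroup generated by such an element has a left-invariant circular ordering \cite{Zhele}, and a countable group with such an ordering embeds in ${\rm Homeo}_+({\mathbb S}^1)$ (see \cite{Caleg}).
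\qed

\subsection{Local indicability}

{\bf Proposition 4.3.} {\it The Artin group of type $F_4$ is locally indicable.}

\para
{\bf Proof.} The group $A$ has generators $\sigma_1,\dots,\sigma_4$, with $m_{1,2}=m_{3,4}=3$, $m_{2,3}=4$, and $m_{1,3}=m_{1,4}=m_{2,4}=2$. The group $W$ has order $1152$ and its center is $\{1,w_0\}$.

\para
Take two copies of $\BB_3$, with standard generators $a_1,a_2$ and $b_1,b_2$. Let the first act on $M=\Z u_1 \oplus \Z u_2$ by the Burau representation at $q=-1$, and let the second act on $M'=\Z v_1 \oplus \Z v_2$ by the Burau representation at $q=1$:
\[
\begin{array}{llll}
a_1u_1=u_1\,, & a_1u_2=u_1+u_2\,, & a_2u_1=u_1-u_2\,, & a_2u_2=u_2\,,\\
b_1v_1=-v_1\,, & b_1v_2=v_1+v_2\,, & b_2v_1=v_1+v_2\,, & b_2v_2=-v_2\,.
\end{array}
\]
Set $L=(M \otimes M') \rtimes (\BB_3 \times \BB_3)$. Since $\BB_3$ maps onto $\Z$ with free kernel, $L$ is locally indicable. Let $z=u_1 \otimes v_1$. We claim that
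\[
\sigma_1 \mapsto (0,a_1)\,, \quad \sigma_2 \mapsto (0,a_2)\,, \quad \sigma_3 \mapsto (z,b_1)\,, \quad \sigma_4 \mapsto (0,b_2)
\]
defines a homomorphism $\psi: A \to L$. All the relations hold in $\BB_3 \times \BB_3$, so it suffices to compare the components in $M \otimes M'$ for the three relations which involve $\sigma_3$. The relation with $\sigma_1$ reads $a_1z=z$, which is true. The relation with $\sigma_4$ reads $z+b_1b_2z=b_2z$, which is true because $b_1b_2v_1=v_2$. The relation with $\sigma_2$ says that $a_2$ fixes $z+b_1a_2z$, and this vector is $u_2 \otimes v_1$.

\para
Modulo $2$, each of the two actions factors through $\Sym_3$ and is transitive on the non-zero vectors. So, $L$ maps onto the group
\[
\bar L=(M \otimes M' \otimes \Z/2\Z) \rtimes (\Sym_3 \times \Sym_3)\,,
\]
which has order $576$. Since $z+b_1z=0$, each $\sigma_i^2$ has trivial image in $\bar L$, thus $\psi$ induces a homomorphism $\bar\psi: W \to \bar L$. The image of $\bar\psi$ maps onto $\Sym_3 \times \Sym_3$, and it contains $(u_2 \otimes v_1,1)$, the image of $(\sigma_3\sigma_2)^2$. The orbit of $u_2 \otimes v_1$ spans $M \otimes M' \otimes \Z/2\Z$, therefore $\bar\psi$ is surjective. Its kernel is then a normal subgroup of order $2$, so it is $\{1,w_0\}$. It follows that
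\[
\Ker \psi \subset \theta^{-1}(\{1,w_0\})=P \cdot \langle \Delta \rangle\,.
\]
Recall that $\Delta$ is central, $P \cap \langle \Delta \rangle=\langle \Delta^2 \rangle$, and $\nu(\Delta^2)=1$. Hence $p\Delta^k \mapsto 2\nu(p)+k$ is a well-defined homomorphism $P \cdot \langle \Delta \rangle \to \Z$, and its kernel is contained in $P$. By Theorem 2.6 and Lemma 2.1.3, the group $P \cdot \langle \Delta \rangle$ is locally indicable. So, the kernel and the image of $\psi$ are both locally indicable, and so is $A$.
\qed

\para
{\bf Theorem 4.4.} {\it An Artin group of spherical type is locally indicable if and only if its Coxeter group is solvable.}

\para
{\bf Proof.} Each of the two properties holds for a finite direct product if and only if it holds for all the factors, so we can assume $W$ to be irreducible. Then $W$ is solvable precisely for the types $A_n$ ($n \le 3$), $B_n$ ($n \le 4$), $D_4$, $F_4$ and $I_2(m)$. By \cite{MulRol}, the Artin groups of these types other than $F_4$ are locally indicable, while, for each type outside this list, the commutator subgroup of $A$ is non-trivial, finitely generated and perfect. Proposition 4.3 supplies the missing case.
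\qed

\section{Artin groups of non-spherical type}

Several problems on Artin groups, such as the $K(\pi,1)$ problem, have been reduced to the free of infinity case (see \cite{GodPar}). An amalgamated product of left-orderable groups need not be left-orderable, so the reduction is not formal here. It becomes possible once we pass to the pure groups.

\para
{\bf Theorem 5.1.} {\it An Artin group $A$ is left-orderable if and only if $A_X$ is left-orderable for every free of infinity subset $X \subset S$.}

\para
{\bf Proof.} The condition is necessary by Theorem 2.5.1. We prove that it is sufficient by induction on $|S|$. We can assume that $m_{s,t}=\infty$ for some $s,t \in S$. Set $X=S \setminus \{s\}$ and $Y=S \setminus \{t\}$. The presentation of $A$ and Theorem 2.5.1 give
\[
A=A_X \ast_{A_{X \cap Y}} A_Y\,,
\]
and $P_X$ and $P_Y$ are left-orderable by induction. Consider the homomorphism
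\[
\Phi: P \to \prod_{a \in A} (P_X \times P_Y)\,, \quad p \mapsto \big( \pi_X(a^{-1}pa),\, \pi_Y(a^{-1}pa) \big)_{a \in A}\,.
\]
Its target is left-orderable. Let $p \in \Ker \Phi \cap aA_Xa^{-1}$. Then $a^{-1}pa \in P \cap A_X=P_X$, thus $a^{-1}pa=\pi_X(a^{-1}pa)=1$. The same argument applies to $Y$. So, $\Ker \Phi$ meets trivially all the conjugates of $A_X$ and of $A_Y$, therefore it is free. By Lemma 2.1, $P$ is left-orderable, and we conclude by Corollary 3.5.
\qed

\para
Theorems 4.1 and 5.1 together give:

\para
{\bf Corollary 5.2.} {\it Every Artin group of FC type is left-orderable.}
\qed

\para
Our last result covers many groups for which $S$ is free of infinity and $W$ is infinite.

\para
{\bf Theorem 5.3.} {\it Every Artin group of extra-large type is left-orderable.}

\para
Its proof requires some combinatorics of $W$ and occupies the next section.

\section{Proof of Theorem 5.3}

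By Theorem 5.1, we can assume that $4 \le m_{s,t}<\infty$ for all $s \neq t$. We can also assume $|S| \ge 2$. By Corollary 3.5, it suffices to show that $P$ is left-orderable.

\para
Let $\ell$ be the word length in $W$. A {\it descent} of $v \in W$ is an element $s \in S$ such that $\ell(vs)<\ell(v)$. A {\it polygon} is a coset $R=vW_{\{s,t\}}$ with $s \neq t$, viewed as a cycle of length $2m_{s,t}$ in the Cayley graph of $W$. It has a unique element $w$ of minimal length, called its {\it gate}, and $\ell(wu)=\ell(w)+\ell(u)$ for all $u \in W_{\{s,t\}}$ (see \cite{Bourb}). We set $d_{s,t}(v)=\ell(v)-\ell(w)$. Two facts will be used repeatedly. If $s$ and $t$ are both descents of $v$, then $d_{s,t}(v)=m_{s,t}$. If $d_{s,t}(v) \ge 2$ and $s$ is a descent of $v$, then $t$ is a descent of $vs$.

\para
Let $K$ be the covering of the presentation complex of $A$ whose fundamental group is $P$. Its vertex set is $W$, and its $1$-skeleton is obtained from the Cayley graph of $W$ by doubling each edge. For a path $L$ in the Cayley graph, we denote by $K_L$ the corresponding doubled path. For a polygon $R=vW_{\{s,t\}}$, we denote by $K_R$ the union of the doubled cycle and of the $2$-cells which lift the relation between $\sigma_s$ and $\sigma_t$ at the vertices of $R$. Then $K$ is the union of the $K_R$'s, and two of them have no $2$-cell in common. We have $\pi_1(K_R) \simeq P_{\{s,t\}}$, and this group injects in $\pi_1(K)$ by Theorem 2.5.1.

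\para
We will build $K$ one polygon at a time, using the following two lemmas.

\para
{\bf Lemma 6.1.} {\it Let $R$ be a polygon with gate $w$. Then there exists a path $L \subset R$ with three edges which contains $w$, and which contains $R \cap R'$ for every polygon $R' \neq R$ whose gate has length at most $\ell(w)$.}

\para
{\bf Lemma 6.2.} {\it Let $L$ be a path with three edges in a polygon $R$. Then the homomorphism $\pi_1(K_L) \to \pi_1(K_R)$ has a left inverse. Moreover, $\pi_1(K_R)$ is left-orderable.}

\para
We first derive the theorem from these lemmas, and prove them afterwards.

\para
{\bf Proof of Theorem 5.3.} Number the polygons $R_1,R_2,\dots$ so that the lengths of their gates do not decrease, and set $Y_k=K_{R_1} \cup \dots \cup K_{R_k}$. We show by induction on $k$ that $Y_k$ is connected, that $\pi_1(Y_k)$ is left-orderable, and, for $k \ge 2$, that $\pi_1(Y_{k-1}) \to \pi_1(Y_k)$ is injective. The case $k=1$ follows from Lemma 6.2.

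\para
Let $k \ge 2$, let $R=R_k$, let $w$ be its gate, and let $L$ be given by Lemma 6.1. The vertex $w$ belongs to $Y_{k-1}$. Indeed, if $w=1$, then $w \in R_1$, and if $w$ has a descent $r$, then any polygon of the form $wW_{\{r,s\}}$ has a shorter gate. So, $Y'=Y_{k-1} \cup K_L$ and $Y_k$ are connected. The complex $Y'$ is obtained from $Y_{k-1}$ by adding vertices and edges, thus $\pi_1(Y')$ is the free product of $\pi_1(Y_{k-1})$ and a free group. In particular, it is left-orderable.

\para
We have $Y_k=Y' \cup K_R$ and, by Lemma 6.1, $Y' \cap K_R=K_L$. The group $\pi_1(K_L)$ injects in $\pi_1(K_R)$, hence in $\pi_1(K)$, hence also in $\pi_1(Y')$. By van Kampen's theorem,
\[
\pi_1(Y_k)= \pi_1(Y') \ast_{\pi_1(K_L)} \pi_1(K_R)\,,
\]
so $\pi_1(Y_{k-1})$ injects in $\pi_1(Y_k)$. The identity of $\pi_1(Y')$ and the left inverse of Lemma 6.2 define a retraction $\pi_1(Y_k) \to \pi_1(Y')$. Its kernel meets every conjugate of $\pi_1(Y')$ trivially, thus it is the free product of a free group and of groups isomorphic to subgroups of $\pi_1(K_R)$. By Lemma 2.1, this kernel is left-orderable, and so is $\pi_1(Y_k)$.

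\para
Finally, $P=\pi_1(K)$ is the increasing union of the groups $\pi_1(Y_k)$, therefore it is left-orderable.
\qed

\subsection{Proof of Lemma 6.1}

We start with a well-known property of the Coxeter groups in which no two generators commute.

\para
{\bf Lemma 6.3.} {\it If $d_{s,t}(v) \ge 2$, then all the descents of $v$ belong to $\{s,t\}$.}

\para
{\bf Proof.} Take a counterexample $(v,s,t)$ with $\ell(v)$ minimal, and let $r \notin \{s,t\}$ be a descent of $v$. We can assume that $s$ is a descent of $v$, so that $t$ is a descent of $vs$. We have $d_{r,s}(v)=m_{r,s}$, thus $d_{r,s}(vs)=m_{r,s}-1 \ge 2$. Since $t \notin \{r,s\}$, the triple $(vs,r,s)$ is a shorter counterexample: a contradiction.
\qed

\para
{\bf Proof of Lemma 6.1.} Write $R=wW_{\{s,t\}}$. Let $v$ be a vertex of $R \cap R'$, where $R'$ is as in the statement. Then $R'=vW_{\{s',t'\}}$, with $\{s',t'\} \neq \{s,t\}$ and $d_{s',t'}(v) \ge d_{s,t}(v)$.

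\para
Suppose that $d_{s,t}(v) \ge 2$. By Lemma 6.3, the descents of $v$ belong to $\{s,t\} \cap \{s',t'\}$. Up to exchanging $s$ and $t$, we can assume that $s$ is a descent of $v$ and that $\{s',t'\}=\{r,s\}$, where $r \notin \{s,t\}$. Then $t$ and $r$ are both descents of $vs$. By Lemma 6.3 again, $d_{s,t}(vs) \le 1$. It follows that $v=wts$, and that $wt$ has a descent outside $\{s,t\}$. So, apart from $w$, $ws$ and $wt$, the only possible vertices of $R \cap R'$ are $wts$, if $wt$ has a descent outside $\{s,t\}$, and $wst$, if $ws$ has a descent outside $\{s,t\}$.

\para
Suppose that $wt$ has a descent $r \notin \{s,t\}$ and that $ws$ has a descent $r' \notin \{s,t\}$. Then $d_{r,t}(wt)=m_{r,t}$, thus $d_{r,t}(w)=m_{r,t}-1 \ge 3$ and $r$ is a descent of $w$. Similarly, $d_{r',s}(w) \ge 3$ and $r'$ is a descent of $w$. Lemma 6.3 gives $r' \in \{r,t\}$, that is, $r'=r$. But then $d_{r,t}(wr) \ge 2$ and $s$ is a descent of $wr$, which contradicts Lemma 6.3.

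\para
Hence one of the two paths $(ws,w,wt,wts)$ and $(wt,w,ws,wst)$ contains the vertices of all the intersections $R \cap R'$. Call it $L$. The cycle $R$ has length at least $8$, so an edge of $R$ with both endpoints in $L$ is an edge of $L$.
\qed

\subsection{Proof of Lemma 6.2}

Using the action of $W$ on $K$, we can assume that $R=W_{\{s,t\}}$ and $L=(1,s,st,sts)$. Set $m=m_{s,t}$. For $1 \le j \le m$, let $g_j=\Pi(\sigma_s,\sigma_t:j-1)$, and let $x_j=g_j\sigma_s^2g_j^{-1}$ if $j$ is odd and $x_j=g_j\sigma_t^2g_j^{-1}$ if $j$ is even. The graph $K_L$ is a chain of three circles, and a free basis of $\pi_1(K_L,1)$ is sent to $x_1,x_2,x_3$.

\para
The group $\pi_1(K_R,1)=P_{\{s,t\}}$ is the fundamental group of the complement of $m$ lines through the origin of $\C^2$, and $x_1,\dots,x_m$ are the standard meridians of these lines. It has the classical presentation with generators $x_1,\dots,x_m$ and relations saying that $x_m \cdots x_2x_1=\Delta^2$ is central (see \cite{OrlTer}, Chapter 5). So, it is the direct product of the infinite cyclic group $\langle \Delta^2 \rangle$ and of the free group with basis $x_1,\dots,x_{m-1}$. In particular, it is left-orderable. Since $m \ge 4$, we obtain the required left inverse by fixing $x_1,x_2,x_3$, and sending to $1$ the element $\Delta^2$ and the $x_j$'s with $4 \le j \le m-1$.
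\qed

\end{document}
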